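\documentclass[12pt]{amsart}
\usepackage[body={17cm,21cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\mathbb G_{\mathrm a}}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\CY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\Nm}{\mathrm N}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PP}{\textbf{(PP)}}
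\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title[Polynomial parametrization]{Polynomial parametrization of integral points: rational parameters suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integer solutions of an arbitrary system of Diophantine equations form a finite union of polynomial families if and only if they can be obtained from finitely many polynomial solutions by giving \emph{rational} values to the parameters. The same holds over every number field. We also show that the following sets are finite unions of polynomial families:
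\begin{enumerate}
\item the integer solutions of $uv=f(z_1,\dots,z_n)$, for every smooth hypersurface $f=0$;
\item the matrices of bounded degree in $\SL_r(\Z[\tau])$.
\end{enumerate}
As a by-product we settle the two smallest equations for which the problem was open. The proof combines additive group actions, which move integral points away from subsets of codimension two, with a bounded form of rational equivalence for zero-cycles on arithmetic schemes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $k$ be a number field with ring of integers $\CO_k$. A subset of $\CO_k^m$ is a \emph{polynomial family} if it is the image of some $\CO_k^r$ under a polynomial map with coefficients in $\CO_k$. Writing the solutions of an equation as a finite union of such families is the most explicit way of solving it. The following problem goes back at least to Skolem \cite{Sk}; see also \cite[Problem~1]{Gr}.

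\begin{ques}\label{q:main}
For which systems of polynomial equations is the set of integral solutions a finite union of polynomial families?
\end{ques}

The question is difficult even when the rational solutions are easy to describe. For example, every element of $\SL_2(\Q)$ is a product of four elementary matrices, but Skolem's question about $x_1x_4-x_2x_3=1$ was answered only in 2010, when Vaserstein \cite{Va} proved that $\SL_2(\Z)$ is a polynomial family.

The known results concern particular classes of equations. For $\SL_n(\CO_k)$ with $n\geqslant3$, a parametrization follows from the bounded generation theorem of Carter and Keller \cite{CK}. After work of Zannier \cite{Za} and Vaserstein, the case of $\SL_2$ was completed over all number rings by Larsen and Nguyen \cite{LN}, and recently over global function fields by Nguyen \cite{Ng}. Vaserstein also treated congruence subgroups and several quadratic equations. Frisch and Lettl \cite{FL} treated ternary forms defining a rational curve. Grechuk has studied Question \ref{q:main} for equations ordered by size. According to his list \cite[Table~1]{Gr}, the smallest open cases are
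\begin{equation}\label{eq:small}
xyz+t^2+1=0\qquad\text{and}\qquad x^3+yz+1=0.
\end{equation}

It is easy to allow rational \emph{coefficients}, as long as the parameters remain integers (cf.\ \cite{Fr}). The purpose of this article is to show that, for every system of equations, one may allow rational \emph{parameters} as well.

\subsection{Notation and terminology}
A \emph{variety} is a separated scheme of finite type over a field. The field is $\Q$ unless another one is named. An open subset is \emph{big} if its complement has codimension at least $2$. We write $\mathbf A_k^f$ for the ring of finite adeles of $k$.

\begin{defi}
Let $X$ be a variety over $k$ and let $\Sigma\subset X(k)$.
\begin{enumerate}
\item $\Sigma$ is \emph{integral} if it is relatively compact in $X(\mathbf A_k^f)$.
\item $\Sigma$ is \emph{covered} in $X$ if there are finitely many $k$-morphisms $\Psi_i:\A^{r_i}\to X$, called \emph{families}, such that $\Sigma\subset\bigcup_i\Psi_i(\CO_k^{r_i})$.
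\item $X$ satisfies \emph{polynomial parametrization}, or \PP, if all its integral sets are covered.
\end{enumerate}
\end{defi}

\subsection{Main results}
Our answer to Question \ref{q:main} is the following criterion.

\begin{thm}\label{thm:criterion}
Let $k$ be a number field, let $X\subset\A^m_k$ be any closed subvariety, and put $\Sigma=X(k)\cap\CO_k^m$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Sigma$ is a finite union of polynomial families.
\item[(ii)] There are finitely many $k$-morphisms $\Phi_i:\A^{n_i}\to X$ with $\Sigma\subset\bigcup_i\Phi_i(k^{n_i})$.
\end{enumerate}
\end{thm}

On the way we parametrize the divisors of the values of a polynomial. Here nothing is assumed about the degree of $f$ or about the rational points of $f=0$.

\begin{thm}\label{thm:uv}
Let $f\in\Z[z_1,\dots,z_n]$ be non-constant, and assume that the scheme $f=0$ is smooth over $\Q$. Then the integer solutions of $uv=f(z_1,\dots,z_n)$ form a finite union of polynomial families.
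\end{thm}

\begin{cor}\label{cor:examples}
The following sets are finite unions of polynomial families:
\begin{enumerate}
\item[(i)] the integer solutions of each of the equations \eqref{eq:small};
\item[(ii)] for all $r$ and $d$, the matrices in $\SL_r(\Z[\tau])$ whose entries have degree at most $d$.
\end{enumerate}
\end{cor}

Theorem \ref{thm:criterion} is deduced from a statement about arbitrary quasi-projective varieties.

\begin{thm}\label{thm:core}
Let $X$ be a quasi-projective variety over a number field $k$ and let $\Phi:\A^n\to X$ be a $k$-morphism. Every integral subset of $X(k)$ contained in $\Phi(k^n)$ is covered.
\end{thm}

\begin{rems}\hfill
\begin{enumerate}
\item For $X=\SL_n$, condition (ii) is Gaussian elimination. So already in this case Theorem \ref{thm:criterion} contains the results of \cite{Va,LN} on $\SL_2$, up to the number of families.
\item One cannot allow rational functions in (ii), as Pell's equation shows. For homogeneous equations one can, by clearing denominators.
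\item One cannot ask for a single family in (i), even for Pythagorean triples \cite{FV}.
\item The theorem is a criterion and not a decision procedure. We do not bound the number of families or their degrees.
\end{enumerate}
\end{rems}

\subsection{Strategy and organization of the paper}
Suppose that $\Phi(a)$ is integral while $a\in\Q^n$ is not. Then, modulo some integer $g$, the point $a$ lies on the boundary of a partial compactification of $\A^n$. A generic projection turns this boundary into a hypersurface $F=0$. So the main task is to parametrize the pairs formed by an integer $g$ and a solution of $F=0$ modulo $g$, for an arbitrary $F$.

Section \ref{se:moving} contains a moving lemma for integral sets. In Section \ref{se:big} we prove \PP\ for big open subsets of affine space. We use this in Section \ref{se:link} to show that being covered is preserved by linear equivalence on the spectrum of a number ring of bounded degree. In Section \ref{se:cycles} we show that boundedly many such equivalences bring any of our pairs into a finite set. Sections \ref{se:uv} and \ref{se:general} deduce the main results.

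Several ideas are borrowed. Comparing two moduli whose unit groups have almost coprime exponents is a device of \cite{BMS,CK}, also used in \cite{Va,LN}. Section \ref{se:cycles} applies it to generalized Jacobians, and may be viewed as a bounded variant of the finiteness theorems for zero-cycles of Bloch \cite{Bl} and Kato--Saito \cite{KS}. In that section, divisors are constructed by Moret-Bailly's method \cite{MB} and specializations are chosen by Ekedahl's method \cite{Ek}. Our $\Ga$-actions are variants of those in \cite{Wi,KZ}. The projection in Section \ref{se:general} is modelled on Gabber's presentation lemma \cite{CHK}.

\subsection{Further conventions}\label{se:conv}
When a point runs through a given set, a quantity is \emph{bounded} if it is bounded independently of that point. A subset of $\A^n(\Q)$ is integral exactly when it has bounded denominators. It is integral in the complement of $f_1=\dots=f_r=0$ if, in addition, the fractional ideal generated by the $f_i(P)$ takes finitely many values. Integral sets are stable under images, fibre products, and preimages by proper morphisms.

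We use the following remark constantly. If $\Sigma$ is covered in $X$ and $\Psi:X\times\A^r\to X'$ is a morphism, then any set of points $\Psi(P,s)$, with $P\in\Sigma$ and $s$ of bounded denominator, is covered in $X'$.

If $B$ is a finite free algebra over a ring and $b\in B$, then $\Nm b$ is the norm of $b$ and $b^\#\in B$ is its adjugate. Thus $bb^\#=\Nm b$. Over a field, $b^\#\neq0$ if and only if $\dim B/bB\leqslant1$. A prime of a number field has \emph{degree one} if it is unramified over $\Q$ and its residue field is a prime field.

\section{Moving integral points}\label{se:moving}

Let $X$ be a smooth geometrically irreducible variety. We call $X$ \emph{mobile} if it has $\Ga$-actions $\alpha_1,\dots,\alpha_r$, not necessarily distinct, such that for every geometric point $P$ the map
\[
\A^r\to X,\qquad s\mapsto\Psi(P,s):=\alpha_r(s_r)\cdots\alpha_1(s_1)P
\]
is dominant. The goal of this section is the following result. Integrality at a prime refers to models fixed in advance.

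\begin{prop}\label{prop:moving}
Let $X$ be mobile, $X_1\subset X$ a big open subset, $h\neq0$ a regular function on $X$, and $\Sigma\subset X(\Q)$ an integral set. For every sufficiently large finite set of primes $T$ and every prime $\ell\notin T$, there is an integral set $\Sigma_1\subset X_1(\Q)$ such that:
\begin{enumerate}
\item $\Sigma_1\subset X_1(\Z_p)$ for all $p\notin T$;
\item on $\Sigma_1$ one has $v_\ell(h)=0$, and $v_p(h)$ is bounded for $p\in T$;
\item if $\Sigma_1$ is covered in $X$, then so is $\Sigma$.
\end{enumerate}
\end{prop}

\subsection{Lifting integral sets}
We say that $Y$ has \emph{strong approximation} if $Y(\Q)$ is dense in $Y(\mathbf A^f_\Q)$. Big open subsets of affine space have this property, by Cao--Xu \cite[Prop.~3.6]{CX} and Wei \cite[Lem.~1.1]{We}.

\begin{lem}\label{le:lift}
Let $f:X'\to X$ be a morphism of varieties, and let $X''\subset X'$ be an open subset such that $X''\to X$ has sections Zariski locally on $X$. Let $\Sigma\subset X(\Q)$ be integral, and assume that the fibres of $f$ over $\Sigma$ have strong approximation. For $T$ sufficiently large and $\ell\notin T$, the set $\Sigma$ is the image of an integral set $\Sigma'\subset X'(\Q)$ which is contained in $X'(\Z_p)$ for $p\notin T$, is contained in $X''(\Z_\ell)$, and is relatively compact in $X''(\Q_p)$ for $p\in T$.
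\end{lem}

\begin{proof}
Spread out finitely many local sections. For $p\notin T$, every point of $\Sigma$ then lifts to $X''(\Z_p)$. For $p\in T$, the closure of $\Sigma$ in $X(\Q_p)$ is compact, so it lies in the image of a compact open subset of $X''(\Q_p)$. These conditions define a non-empty open adelic subset of each fibre, and we choose a rational point in it.
\end{proof}

The lemma applies to torsors under vector bundles. Integral sets also lift to $\Gm$-torsors, by the same proof and the equality $(\mathbf A_\Q^f)^\times=\Q^\times\widehat\Z^\times$.

\subsection{Proof of Proposition \ref{prop:moving}}
Put $\Psi_2(P,s,s')=\Psi(\Psi(P,s),s')$, and fix a geometric point $P$. Each $\Psi(\cdot,s')$ is an automorphism. Hence $\Psi_2(P,\cdot,\cdot)$ is smooth at $(s,s')$ as soon as $\Psi(P,\cdot)$ is smooth at $s$ or $\Psi(\Psi(P,s),\cdot)$ is smooth at $s'$. By generic smoothness, $\Psi_2(P,\cdot,\cdot)$ is therefore smooth on a big open subset of $\A^{2r}$. It follows that the fibres of
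\[
X':=\Psi_2^{-1}(X_1)\to X,\qquad (P,s,s')\mapsto P,
\]
are big open subsets of $\A^{2r}$.

Let $X''\subset X'$ be the locus where $h\circ\Psi_2\neq0$. It is open in $X\times\A^{2r}$ and maps onto $X$, so it has constant sections locally on $X$. Apply Lemma \ref{le:lift} and put $\Sigma_1=\Psi_2(\Sigma')$. Then (1) and (2) hold. We recover $\Sigma$ from $\Sigma_1$ by applying the inverse actions with parameters of bounded denominator, which gives (3).\qed

\section{Big open subsets of affine space}\label{se:big}

In this section we prove the following tool.

\begin{thm}\label{thm:big}
Every big open subset of $\A^n_\Q$ satisfies \PP.
\end{thm}

\subsection{Integers prime to an element of an order}\label{se:order}
Let $R=\Q[t]$ be a polynomial ring in finitely many variables. Let $F\in R[X]$ be monic of degree $D\geqslant2$, and let $x_0,q\in R$ satisfy $(F(x_0),q)=R$. Put
\[
O=R[X]/(F)=R[\theta],\qquad\beta_0=x_0-\theta,
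\]
so that $\Nm\beta_0=F(x_0)$. For $c\in\Q^\times$, let $\CQ_c$ be the variety of triples $(t,u,\kappa)$, with $u$ a scalar and $\kappa\in O$, such that
\[
(u,\Nm\beta)\neq(0,0),\qquad\text{where }\beta=c\beta_0+q\kappa .
\]
We write its points as $(u,\beta)$.

\begin{prop}\label{prop:order}
Fix a finite set of primes $T$ and a prime $\ell\notin T$ with $\ell>2^D$. Consider a set of integral values of $(t,u)$, for each of which:
\begin{enumerate}
\item $F\in\Z[X]$ and $x_0,q\in\Z$, the discriminant of $F$ divides $q$, and $\ell\nmid q$;
\item $q=q_0q_1$, where $q_0$ is a bounded product of primes of $T$ and $q_1$ is prime to $T$;
\item $u$ is prime to $\ell q$, and $F(x_0)$ is prime to $q_1u$.
\end{enumerate}
Then the corresponding set of points $(u,\beta_0)$ is covered in $\CQ_1$.
\end{prop}

\begin{proof}
We use four operations. Each is a morphism in the point and in the auxiliary parameters.
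\begin{enumerate}
\item[(a)] $u\mapsto u+s\Nm\beta$.
\item[(b)] $\beta\mapsto\beta+qu\kappa'$, with $\kappa'\in O$.
\item[(c)] The isomorphism $\CQ_\ell\to\CQ_1$, $(u,\beta)\mapsto(\ell u,\beta/\ell)$.
\item[(d)] Take a polynomial $U(S)$ of degree $\leqslant2D$ with $U(0)=u$, and $B(S)\in O[S]$ of degree $\leqslant2$ with $B(0)=\beta$. Let $\rho$ be the resultant of $U$ and $\Nm B$, both taken with formal degree $2D$. Send $(u,\beta)$ to $(U(sq\rho),B(sq\rho))$.
\end{enumerate}
In (d), the parameters are $s$ and the non-constant coefficients of $U$ and $B$. The result lies in $\CQ_c$: where $\rho\neq0$ the polynomials $U$ and $\Nm B$ have no common root, and where $\rho=0$ the point does not move.

We shall reach each given point from the family $u=1$ of $\CQ_\ell$ by the sequence (d), (d), (c), (a), (b). Specialize $t$, and now let $O=\Z[\theta]$. Write $O\otimes\Q=\prod_jK_j$ with $[K_j:\Q]=d_j$. The maximal order $\widetilde O$ satisfies $q\widetilde O\subset O$. Congruences between algebraic integers are taken in $\widetilde O$. Put $m=\ell^{D!}-1$.

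\textbf{Step I: Extracting an $m$-th root.}
We choose $\beta\in\widetilde O$ with
\[
\beta\equiv\beta_0\pmod{q_1^2u},\qquad\beta\equiv1\pmod{q_0},
\]
whose components are totally positive and generate primes of degree one, of distinct large norms $p_j$, such that $u/\ell$ is an $m$-th power modulo every $p_j$. Chebotarev's theorem allows this. Indeed $K_j(\sqrt[m]{u/\ell})/K_j$ is totally ramified above $\ell$, so it is linearly disjoint from the narrow ray class field of $K_j$ modulo $q^2u$. We have $\beta\in O$ and $(\beta-\beta_0)/(qu)\in q_0^{-2}O$.

Put $\Lambda=\prod_j(p_j-1)$. Choose an integer $z\geqslant1$ prime to $\ell\Lambda$ with
\[
\ell z^m\equiv u\pmod{\Nm\beta},\qquad z\equiv1\pmod q.
\]

\textbf{Step II: A second modulus.}
Put $s_1=q(\Nm\beta)^{2D}$, and let $\Lambda'$ be the part of $\Lambda$ prime to $\ell$. Choose $\beta'\in\widetilde O$ with
\[
\beta'\equiv\ell\pmod{qs_1\Lambda'},\qquad\beta'\equiv2\pmod\ell,\qquad\beta\beta'\equiv1\pmod z,
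\]
whose components are totally positive and have distinct large prime norms $p'_j$. Then $(\beta'-\ell)/s_1$ and $(\beta\beta'-1)/z$ lie in $O$.

We have $p_j'\equiv2^{d_j}\not\equiv1\pmod\ell$ and $p_j'\equiv\ell^{d_j}\pmod{\Lambda'}$. So $\gcd(p'_j-1,\Lambda)$ divides $m$. Hence some $n\geqslant1$ is divisible by every $p'_j-1$ and is congruent to $m$ modulo $\Lambda$. For this $n$,
\begin{equation}\label{eq:zn}
z^n\equiv1\pmod{\Nm\beta'},\qquad z^n\equiv z^m\pmod{\Nm\beta}.
\end{equation}

\textbf{Step III: Raising to the $n$-th power.}
Let $B(S)=1+(1+S)(S+\gamma)$, where $\gamma\in O$ is determined by $B(z-1)=\beta\beta'$. Then $\Nm B$ is monic of degree $2D$ and $\Nm B(-1)=1$. By Euclidean division there is $U\in\Z[S]$ of degree $\leqslant2D$ with
\[
U\equiv(1+S)^n\pmod{\Nm B},\qquad U(0)=1.
\]
The resultant is $\rho=\pm(\Nm B(-1))^n=\pm1$.

As $q$ divides $z-1$, the point $(1,B(0))$ of $\CQ_\ell$ has bounded denominator. Operation (d), with integer parameters, takes it to $(U(z-1),\beta\beta')$. By \eqref{eq:zn},
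\[
U(z-1)=1+c\Nm\beta'\equiv z^m\pmod{\Nm\beta}\qquad\text{for some }c\in\Z.
\]

\textbf{Step IV: Removing $\beta'$.}
Let $B'(S)=\ell+S(S+\gamma')$, where $\gamma'\in O$ is determined by $B'(s_1)=\beta'$. Consider the curve
\[
S\mapsto\bigl(1+c\Nm B'(S),\ \beta B'(S)\bigr).
\]
Its resultant is $\pm(\Nm\beta)^{2D}=\pm s_1/q$, and resultants do not change when $S$ is translated. So (d) takes the point at $S=s_1$ to the point at $S=0$, which is $(1+c\ell^D,\ell\beta)$.

Since $\Nm\beta'\equiv\ell^D\pmod{\Nm\beta}$, we have $\ell(1+c\ell^D)\equiv u\pmod{\Nm\beta}$. Thus (c) and (a) lead to $(u,\beta)$, and (b) leads to $(u,\beta_0)$.
\end{proof}

\subsection{Returning to elements of the form $x-\theta$}

\begin{lem}\label{le:retract}
Let $(u,\beta)$ be a point of $\CQ_1$ over a polynomial ring $R'$ in which $q\neq0$. There are $x,u'\in R'$ with $(F(x),qu')=R'$, such that $x=x_0$ and $u'=u$ at every point where $\beta=\beta_0$ and $q\neq0$.
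\end{lem}

\begin{proof}
Let $\varphi$ be the linear form giving the coefficient of $\theta^{D-1}$. Put $\mu=\varphi(\beta^\#)$ and $\lambda=-\varphi(\beta_0\beta^\#)$. For $\beta=\beta_0$ one gets $(\lambda,\mu)=(0,1)$. Therefore $(\lambda,\mu)\equiv(0,1)\pmod q$. We view elements of $O$ as polynomials of degree $<D$.

Suppose that, at a geometric point, $F$ and $\beta$ have a common root $\theta_0$. Then either $\beta^\#=0$, or $\beta$ generates the ideal $(\theta-\theta_0)$. In both cases $(\theta-\theta_0)\beta^\#=0$, and hence
\begin{equation}\label{eq:direction}
\lambda+\mu(x_0-\theta_0)=0.
\end{equation}

The element $\Nm\beta$ is comaximal with $qu$, so it divides $1+quf$ for some $f\in R'$. Define
\[
(a,b)=(qu,\,1+quf)-f\bigl(\mu qu-\lambda(1+quf)\bigr)(\lambda,\mu),\qquad\eta=a+b\beta_0,\qquad G=\Nm\eta.
\]
The pair $(a,b)$ is the image of a unimodular pair under a transvection, so it is unimodular. Also $(a,b)\equiv(0,1)\pmod q$. At a common root $\theta_0$ of $F$ and $\beta$ we have $1+quf=0$, so \eqref{eq:direction} gives $\eta(\theta_0)=qu\neq0$. Thus $F$, $\beta$ and $\eta$ never have a common root.

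As $G\equiv a^D\pmod b$, we can write $1-bc=G^2e$ with $c,e\in R'$. Put $b'=1+(1-b)c$ and $x_1=x_0+ab'$. Then $1-bb'=(1-b)G^2e$, and
\[
x_1-\theta=\eta\eta',\qquad\text{where }\eta'=b'+(1-b)Ge\,\eta^\#\beta_0.
\]
So $F(x_1)=GG'$ with $G'=\Nm\eta'$. Moreover $b^DG'\equiv1$ modulo $G$, and also modulo $1-b$. Put
\[
u_1=1+b^DG'\,(\beta(x_1)-1).
\]
Where $G'=0$ we have $u_1=1$. Where $G=0$, the value $x_1$ is a common root of $F$ and $\eta$, so $u_1=\beta(x_1)\neq0$. Hence $(F(x_1),u_1)=R'$.

Modulo $q$ we have $x_1\equiv x_0$ and $u_1\equiv0$. Set $x=x_1+u_1$ and $u'=-u_1/q$. Then $(F(x),qu')=R'$. Where $\beta=\beta_0$ we find $(a,b)=(qu,1)$, $x_1=x_0+qu$ and $u_1=-qu$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:big}}
We argue by induction on $n$, the case $n\leqslant1$ being trivial. Let $U=\A^n\setminus Z$ be big.

The variety $U$ is mobile. Indeed, if $P\in U$ and $e$ is a general vector, the line through $P$ in direction $e$ misses the projective closure of $Z$. So there is a polynomial $\rho$, invariant under translation along $e$, which vanishes on $Z$ but not at $P$. Finitely many of the actions $z\mapsto z+s\rho(z)e$ span the tangent space at every point of $U$.

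Enlarge $Z$ to a reduced subscheme $Z_1$ of pure codimension $2$ and degree $D\geqslant2$. Take general linear coordinates $(w,x,y)$, with $w\in\A^{n-2}$. By Noether normalization and the primitive element theorem, on $Z_1$ we have
\[
F(w,x)=0,\qquad q(w)y=h(w,x).
\]
Here $F$ is monic and separable of degree $D$ in $x$, and $q$ is a non-zero multiple of its discriminant. The open subsets
\[
W=\{(F,q)\neq(0,0)\}\subset\A^{n-1},\qquad U_1=\{(w,x)\in W,\ (F,qy-h)\neq(0,0)\}\subset U
\]
are big. Apply Proposition \ref{prop:moving} to $U_1$ and the function $qF$, with $T$ large and $\ell>2^D$. It remains to cover the resulting set $\Sigma_1$.

After rescaling $x,F,q,h$ by products of primes of $T$, conditions (1) and (2) of Proposition \ref{prop:order} hold on $\Sigma_1$, and $F(w,x)$ is prime to $q_1$. For each point of $\Sigma_1$, choose an integer $u$ prime to $\ell q$ and to $T$, and congruent to $qy-h$ modulo the part of $F(w,x)$ prime to $T$. Then (3) holds, and
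\begin{equation}\label{eq:label}
(qy-h-u)/F(w,x)\quad\text{has bounded denominator.}
\end{equation}

By induction, the image of $\Sigma_1$ in $W$ is covered. Each family $(w(t),x_0(t))$ puts us in the setting of \S\ref{se:order}. Proposition \ref{prop:order} and Lemma \ref{le:retract} give finitely many polynomial triples $(w,x,u')$, with $F(w,x)$ comaximal with $qu'$, which take all the required values $(w,x,u)$.

For such a triple write $1=q^*q+F^*F(w,x)$, and put $y=q^*(h+u')+sF(w,x)$. Then $qy-h\equiv u'\pmod{F(w,x)}$, so we have a family in $U_1$. By \eqref{eq:label}, it takes the required value of $y$ for an $s$ of bounded denominator.\qed

\section{Linkage along horizontal curves}\label{se:link}

\subsection{Main result}\label{se:setting}
In this section and the next, $z=(w,X)$ denotes the coordinates of $\A^{d}\times\A^1$, with $d\geqslant1$. We fix a squarefree polynomial $F\in\Z[w,X]$, monic of positive degree in $X$, and a non-zero multiple $\delta\in\Z[w]$ of its discriminant. Put
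\[
S=\{(g,v,z):gv=F(z)\},\qquad\CY=\Spec\Z[z,1/\delta]/(F).
\]

A \emph{residual point} is a pair $(g,y)$ with $g\geqslant1$ and $y\in\CY(\Z/g)$. A set of residual points is \emph{covered} if the set of all integer points $(g,F(z)/g,z)$ with $z\equiv y\pmod g$ is covered in $S$. The variety $S$ has the automorphisms
\begin{equation}\label{eq:aut}
(g,v,z)\mapsto(cg,v/c,z),\qquad(g,v,z)\mapsto\Bigl(g,\ v+\frac{F(z+g\kappa)-F(z)}g,\ z+g\kappa\Bigr).
\end{equation}
Hence finite sets of residual points are covered. Likewise, being covered is not affected by adding or removing a bounded factor of $g$.

A \emph{curve with denominator} $q_0\geqslant1$ is a pair $(L,x)$, where $L$ is a finite \'etale $\Q$-algebra with maximal order $\CO_L$, and $x\in\CO_L^{d+1}$ satisfies $F(x)=0$ and $\delta(x)\mid q_0$. Its \emph{degree} is $[L:\Q]$. An ideal $\fa\subset\CO_L$ is \emph{cyclic} if $\CO_L/\fa\simeq\Z/g$ for some $g\geqslant1$. If $\fa$ is also prime to $q_0$, it defines the residual point $[\fa]=(g,x\bmod\fa)$. Every ray class of $L$ contains cyclic ideals prime to any given integer: take one prime of degree one in each factor of $L$, with distinct norms.

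\begin{prop}\label{prop:link}
For every $D$ there are integers $c,k\geqslant1$ with the following property. Say that two residual points are \emph{$D$-linked} if they are $[\fa]$ and $[\fb]$, where $\fa,\fb$ are cyclic ideals on one curve of degree $\leqslant D$ with some denominator $q_0$, prime to $cq_0$ and in the same ray class modulo $(cq_0)^k$. Then the residual points which are $D$-linked to a member of a given covered set form a covered set.
\end{prop}

Neither the curve nor $q_0$ is assumed to be bounded.

\subsection{Proof of Proposition \ref{prop:link}}
We may treat curves of degree exactly $D$, and one family $(g,v,z)\in S(\Q[t])$ with $g\neq0$ at a time.

\textbf{Step I: An auxiliary affine space.}
Let $R$ be obtained from $\Q[t]$ by adjoining as independent variables the coefficients of the following data:
\begin{itemize}
\item a monic polynomial $s(\theta)$ of degree $D$, with constant term $gs_0$, and we put $B=R[\theta]/(s)$;
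\item a polynomial $\eta(\theta)$ of degree $<D$, with constant term $g\eta_0$;
\item a scalar $q'$, a vector $\kappa\in B^{d+1}$, and an element $\sigma\in B$.
\end{itemize}
Modulo $g$, both $s$ and $\eta$ vanish at $0$. So $\Nm\eta=gr$ with $r\in R$. Put $q=rq'$ and $x=z+q^{-2}\eta\kappa$. Since $g=\eta\eta^\#/r$, we have $F(x)=\eta V$ with $V\in q^{-2\deg F}B$.

Put $k_0=2\deg F+2$, and let $x'$ be obtained from $x$ by adding $q^{k_0}\sigma V$ to the last coordinate. By Taylor's formula,
\begin{equation}\label{eq:secant}
F(x')=\eta'V,\qquad\eta'=\eta+q^{k_0}\sigma\Delta,\qquad\Delta\equiv F_X(x)\pmod{VB[1/q]}.
\end{equation}
Here $q^2x'\in B^{d+1}$ and $\eta'\in\eta+q^2B$. Therefore $g'=\Nm\eta'/r$ lies in $R$, and $g'\equiv g\pmod q$. Let $W\subset\Spec R$ be the open subset where $g'\neq0$ or $q\eta'^\#\neq0$.

We claim that $W$ is big. A point outside $W$ satisfies either $g=q=0$, or $q\neq0$ and $\dim B/\eta'B\geqslant2$. The first locus has codimension $\geqslant2$, since $r$ is a non-zero polynomial for every value of $t$. Indeed $r=\pm s_0$ when $D\geqslant2$ and $\eta=\theta$, while $r=\eta_0$ when $D=1$.

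Suppose that the second locus contains an open part of a divisor. Over the geometric generic point of the variables other than $\sigma$, the algebra $B$ is split. There, each component of $\eta'$ is a non-zero polynomial in the corresponding component of $\sigma$ alone, so two components vanish only in codimension $2$. Thus the equation of the divisor does not involve $\sigma$. Setting $\sigma=0$, we find that $\deg\gcd(s,\eta)\geqslant2$ along a divisor. But this condition has codimension $\geqslant2$ where $g\neq0$, and it fails for $\eta=\theta$ where $g=0$. The claim follows.

\textbf{Step II: Special links.}
Let $\fa,\fb$ be cyclic ideals on a curve $(L,x)$ with denominator $q_0$. We call the pair $(\fa,\fb)$ \emph{special} if there are
\begin{itemize}
\item a generator $\theta\in\CO_L$ of $L$, of index $i=[\CO_L:\Z[\theta]]$, and
\item an invertible ideal $\fr\subset i\CO_L$ with $\fa\fr$ principal,
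\end{itemize}
such that $\fa$ and $\fb$ are prime to $q=q_0\Nm\fr$ and lie in the same ray class modulo $q^{k_0+2}$. We first prove the proposition for special pairs.

Take an integral value of $t$ with $g=\Nm\fa$ and with $z\in\Z^{d+1}$ congruent to $x$ modulo $\fa$. Translate $\theta$ by an integer so that $\theta\in\fa$, and let $s$ be its characteristic polynomial. Then $q\CO_L\subset\fr\subset\Z[\theta]$. Let $\eta$ generate $\fa\fr$. The constant terms of $s$ and $\eta$ are multiples of $g$, and $r=\pm\Nm\fr$. Take $q'=\pm q_0$ and $\kappa=q^2(x-z)/\eta$, whose entries lie in $q\CO_L$.

For these values, the $x$ of Step I is the given one. So $V=0$ and $x'=x$. The ideal $\fb\fr$ has a generator in $\eta+q^{k_0+2}\CO_L$. Since $F_X(x)\mid\delta(x)\mid q$, formula \eqref{eq:secant} shows that this generator equals $\eta'$ for some $\sigma\in q\CO_L$. Then $g'=\pm\Nm\fb$.

If $p\mid g'$, then $p\nmid q$ and $\Z[\theta]/(p,\eta')=\F_p$, because $\fb$ is cyclic. So $q\eta'^\#\not\equiv0\pmod p$. Hence the integer points just constructed form an integral subset of $W$. By Theorem \ref{thm:big} they are covered in $W$.

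\textbf{Step III: From families in $W$ to families in $S$.}
Consider a family in $W$, with coordinate ring $R'$, and extend the scalars of $B$ to $R'$. There are $\alpha\in R'$ and a linear form $\varphi:B\to R'$ with
\[
1=\alpha g'+q\varphi(\eta'^\#).
\]
Modulo $g'$, the elements $q$ and $r$ are units, and the fibres of $B/\eta'B$ have dimension at most $1$. So this algebra is generated by $1$ as a module, and its annihilator is its Fitting ideal $(\Nm\eta')$. Thus $R'/g'\to B/(\eta',g')$ is an isomorphism. Let $\chi:B[1/q]\to R'/g'$ be the resulting homomorphism.

For $b\in B$ we have $b\eta'^\#\equiv\chi(b)\eta'^\#\pmod{g'}$. Hence
\[
z'=\varphi(\eta'^\#)\,\varphi(q^2x'\eta'^\#)\in R'^{\,d+1}
\]
lifts $\chi(x')$. By \eqref{eq:secant}, $g'$ divides $F(z')$. So $(g',F(z')/g',z')$ is a family in $S$.

Evaluate it at one of the points of Step II, and let $z_*\in\Z^{d+1}$ be congruent to $x$ modulo $\fb$. Then $q^2(x-z_*)=\eta'b$ with $b\in\Z[\theta]^{d+1}$, and
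\[
z'=(1-\alpha g')^2z_*+g'r\,\varphi(\eta'^\#)\varphi(b).
\]
So $(z'-z_*)/g'$ has bounded denominator. By \eqref{eq:aut}, the points $[\fb]$ are covered.

\textbf{Step IV: A link is a composite of two special links.}
There is $c_0=c_0(D)$ such that, for every $L$ and every finite set of primes $\Pi$, some generator $\theta\in\CO_L$ has index $i$ with $v_p(i)\leqslant v_p(c_0)$ for all $p\in\Pi$. This is a local question. For $p>D$ the ring $\CO_L\otimes\Z_p$ is monogenic. For $p\leqslant D$ there are only finitely many \'etale $\Q_p$-algebras of degree $D$. Put $c=c_0^D$ and $k=k_0+2$.

Let $\fa,\fb$ be as in the proposition. Given $\Pi$, choose $\theta$ as above and put $\fr=i\fr'$, where $\fr'$ is an integral ideal prime to $\Pi$ in the class of $\fa^{-1}$. Doing this for the primes dividing $\Nm\fa\,\Nm\fb$, we get an integer $q_1=q_0\Nm\fr_1$. Doing it again for the primes dividing $q_1\Nm\fa\,\Nm\fb$, we get $q_2=q_0\Nm\fr_2$. Both are prime to $\fa\fb$, and $\gcd(q_1,q_2)$ divides $cq_0$.

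Write $\fb=a\fa$ with $a\equiv1\pmod{(cq_0)^k}$. By weak approximation, $a=a_1a_2$ with $a_j$ prime to $q_1q_2$ and $a_j\equiv1\pmod{q_j^k}$. Let $\fc$ be a cyclic ideal in the ray class of $a_1\fa$ modulo $(q_1q_2)^k$. Then $(\fa,\fc)$ and $(\fc,\fb)$ are special.\qed

\section{Bounded equivalence of zero-cycles}\label{se:cycles}

We keep the notation of \S\ref{se:setting}. The following is the arithmetic core of the article.

\begin{thm}\label{thm:residual}
There are integers $M$ and $D$ such that every residual point $(g,y)$ with $g$ prime to $M$ can be brought into a fixed finite set by boundedly many $D$-links and the removal of a bounded factor. In particular, these residual points form a covered set.
\end{thm}

\subsection{Overview of the proof}
We join a closed point of $\CY$ to a fixed base point by an algebraic curve $\Gamma$, and consider their difference in the generalized Jacobian of $\Gamma$ over $\F_p$. A first link makes this difference divisible by a fixed integer $m$. We then lift its $m$-th part to a number field of bounded degree. We multiply the lift by an integer which acts as $m$ at the given prime and as $0$ at an equivalent prime. This integer is unbounded, but the multiple is still represented by a divisor of bounded degree. That divisor is the horizontal curve along which we link.

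\subsection{Curves and generalized Jacobians}\label{se:jac}
Fix $w_0\in\Z^d$ with $\delta(w_0)\neq0$, and put $q_0=|\delta(w_0)|$. Fix a totally imaginary Galois number field $K$ over which $F(w_0,X)$ splits. For $w\in\A^d$ consider the smooth affine curve
\[
\Gamma_w=\{(\tau,X):\ F(w_0+\tau(w-w_0),X)=0,\ \ \delta(w_0+\tau(w-w_0))\neq0\}.
\]
It maps to $\CY$, and each of its geometric components contains a point above $\tau=0$. Hence there is a dense open subset $V\subset\A^d_\Z$, contained in $\delta\neq0$, with the following property. Over $V\times\Spec\CO_K$, the family $\Gamma_w$ is a disjoint union of relative curves $\Gamma=\overline\Gamma\setminus\partial$. Here $\overline\Gamma$ is smooth and projective with geometrically connected fibres, $\partial$ is finite \'etale and non-empty, and $\Gamma$ has a chosen section $P_0$ above $\tau=0$.

Let $J$ be the generalized Jacobian of $(\overline\Gamma,\partial)$. It is an extension of an abelian scheme by a torus. Fix an integer $e\geqslant10(\operatorname{genus}(\overline\Gamma)+\deg\partial)$ for all the components. We use two classical facts.

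\begin{enumerate}
\item[(J1)] The map $\Sym^e\Gamma\to J$, $E\mapsto E-eP_0$, is a Zariski locally trivial bundle of affine spaces. This follows from Riemann--Roch (cf.\ \cite[Ch.~V]{Se1} and \cite[\S3]{MB}).
\item[(J2)] Take a fibre over $\F_p$, with $p$ large. Every class of degree $e$ contains a sum of $e$ distinct points of $\Gamma(\F_p)$, one of which may be prescribed.
\end{enumerate}
To see (J2), recall Weil's bound $\sum_{y\in\Gamma(\F_p)}\chi(y-P_0)=O(\sqrt p)$ for non-trivial characters $\chi$ of $J(\F_p)$ (cf.\ \cite[Ch.~9]{Ro}). It shows that, for $r>2\dim J$, the number of $r$-tuples of rational points in a given class is $(1+o(1))p^{r-\dim J}$. Use this for $r=e-1$, and use it for $r=e-2$ and $r=e-3$ to discard repetitions.

We now fix the constants, in the following order.
\begin{itemize}
\item Put $D_0=[K:\Q]e^{2e+1}$ and $D=5D_0\deg_XF$. Let $c,k$ be given by Proposition \ref{prop:link}.
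\item Put $\fm=(cq_0)^k$, and let $H_0$ be the ray class field of $K$ modulo $\fm$.
\item Choose two large primes $\ell_1\neq\ell_2$ which split completely in $H_0$, and points $w_i\in V(\F_{\ell_i})$.
\item Let $m$ be the product of the orders of the groups $J(\F_\fl)$ at $w_i$, over $i=1,2$, all components $\Gamma$, and all primes $\fl\mid\ell_i$ of $K$.
\end{itemize}

A \emph{relation} is a zero-cycle on $\CY$ of the form $x_*\dv(a)$. Here $(L,x)$ is a curve of degree $\leqslant D_0$ with denominator $q_0$, the element $a\in L^\times$ satisfies $a\equiv1\pmod\fm$, and $\dv(a)$ is a sum of $2e$ terms $\pm\fq$, where each $\fq$ is a prime with prime residue field.

\subsection{Producing relations}

\begin{lem}\label{le:relation}
Let $w\in\Z^d$ reduce to $w_1$ and $w_2$, and let $\Gamma$ be a component of $\Gamma_w$ over $K$. Let $\fp$ be a prime of $K$ above a large prime $p$ which splits completely in $H_0$ and satisfies $w\in V(\Z_p)$. Let $\Delta$ and $\Delta'$ each be a sum of $e$ distinct points of $\Gamma(\F_\fp)$. Assume that $\Delta-\Delta'=m\zeta$ in $J(\F_\fp)$, where the order of $\zeta$ is prime to some $\ell\in\{\ell_1,\ell_2\}$. Then the image of $\Delta-\Delta'$ in $\CY$ is a sum of two relations.
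\end{lem}

\begin{proof}
Let $N_0$ be the order of $\zeta$. Let $N$ be the product of $N_0$ and the part of $m$ prime to $\ell$, and put $K_N=K(J[N])$. Call a finite place $v$ of $K$ \emph{good} if $w\in V(\CO_v)$, and \emph{bad} otherwise.

For good $v$, let $\Omega_v=\Omega_v'\subset\Gamma(\overline K_v)$ be the set of integral points. For bad $v$, let $\Omega_v$ be the neighbourhood of $P_0$ on which $\tau$ is integral and $\delta$ divides $q_0$. If a reduced divisor over a number field is supported in $\Omega_v$ at all places, it defines a curve with denominator $q_0$.

Let $v$ be bad, and let $K'$ be one of the finitely many extensions of $K_v$ of degree $\leqslant e^{2e}$. By (J1), there is an open subgroup $J^+(K')\subset J(K')$ all of whose elements have the form $E-eP_0$, with $E\in\Sym^e\Gamma(K')$ supported in $\Omega_v$. Choose a disc $\Omega'_v\subset\Omega_v$ around $P_0$ such that $P-P_0\in J^+(K')$ for all such $K'$ and all $P\in\Omega_v'\cap\Gamma(K')$.

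\textbf{Step I: Lifting points.}
By (J2) there are $y_1,\dots,y_{2e}\in\Gamma(\F_\fp)$ with
\[
\zeta=\sum_{i\leqslant e}(y_i-P_0),\qquad\Delta'=\sum_{i>e}y_i.
\]
Let $\Pi$ consist of $\fp$, the bad places, the places dividing $\fm$, and the places ramified in $K_N$. By Riemann--Roch there are functions $\psi_e$ and $\psi_{e-1}$ on $\overline\Gamma$ which vanish on $\partial$ and have polar divisors $eP_0$ and $(e-1)P_0$.

For $i=1,\dots,2e$ in turn, we construct an extension $L_i/K$. Take a large place $v_i\notin\Pi$ unramified in $L_1,\dots,L_{i-1}$. By strong approximation in the fibre of (J1) over $0$, there is a divisor in that fibre, defined over $K$, which:
\begin{enumerate}
\item is supported in $\Omega'_v$ for every $v$;
\item reduces at $\fp$ to a sum of distinct rational points including $y_i$;
\item has a simple $K_v$-rational point for every $v\in\Pi$;
\item is a single totally ramified point of degree $e$ over $K_{v_i}$.
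\end{enumerate}
Indeed these conditions are open, and they can be met locally. At $\fp$, use (J2). At the other places of $\Pi$, use $eP_0+\dv(1+\varepsilon\psi_{e-1})$ with $\varepsilon\neq0$ small. At $v_i$, use $eP_0+\dv(1+\pi\psi_e)$ with $\pi$ a uniformizer; its local equation at $P_0$ is Eisenstein.

By (4) this divisor is a closed point $P_i$. Let $L_i$ be its residue field. Again by (4), the algebra $L=L_1\otimes_K\dots\otimes_KL_{2e}$ is a field, linearly disjoint from $K_N$ over $K$. By (3), above every $v\in\Pi$ it has a place with completion $K_v$. By (2), it has a prime $\fP\mid\fp$ of degree one at which every $P_i$ reduces to $y_i$. Put
\[
\xi=\sum_{i\leqslant e}(P_i-P_0)\in J(L),\qquad E'=\sum_{i>e}P_i.
\]

\textbf{Step II: An equivalent prime.}
Let $H$ be the ray class field of $L$ modulo $\fm$. By linear disjointness, $H\cap LK_N=LA$ for an abelian subextension $A/K$ of $K_N$. The extension $A/K$ is unramified outside $\Pi$. At $v\in\Pi$ its conductor divides $\fm$, as one sees at a place of $L$ with completion $K_v$. Hence $A\subset H_0$.

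Let $\fl\mid\ell$ be a prime of $K$. Both $\fl$ and $\fp$ split in $A$. So some automorphism of $HK_N/L$ induces the Frobenius of $\fP$ on $H$ and a Frobenius of $\fl$ on $K_N$. By Chebotarev's theorem, there is a prime $\fQ$ of $L$, of degree one and large norm, such that
\[
\fP\fQ^{-1}=(a)\ \text{ with }a\equiv1\!\!\pmod\fm,\qquad J(\F_\fQ)[N]\simeq J(\F_\fl)[N].
\]
The last group is killed by $m$. If a prime $r$ divides $N_0$, then $r^{v_r(m)+1}$ divides $N$, so $J(\F_\fQ)$ has no element of that order. Therefore, if $N_1$ is the order of $\xi$ modulo $\fQ$, then $\gcd(N_0,N_1)$ divides $m$. Choose $n$ with
\[
n\equiv m\pmod{N_0},\qquad n\equiv0\pmod{N_1}.
\]

\textbf{Step III: Two horizontal curves.}
The point $E'-eP_0+n\xi$ of $J(L)$ is integral at the good places and lies in $J^+$ at the bad ones. It reduces to $\Delta-eP_0$ at $\fP$, and to $E'-eP_0$ at $\fQ$. By (J1) and strong approximation, it equals $E-eP_0$ for a divisor $E$ over $L$ which is supported in $\Omega_v$ at all places, reduces to $\Delta$ at $\fP$, and has the same reduction $\Theta$ as $E'$ at $\fQ$.

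The divisors $E$ and $E'$ are reduced, because their reductions at $\fP$ are. So they define curves of degree $D_0$ with denominator $q_0$. As $\fQ$ has large norm, $\Theta$ is a sum of distinct rational points. Hence $\fP$ and $\fQ$ split completely in both curves. On them, the element $a$ gives the relations $\Delta-\Theta$ and $\Delta'-\Theta$. Their difference is $\Delta-\Delta'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:residual}}\hfill

\textbf{Step I: Choosing $M$.}
There are a dense open subset $V'\subset V$ and a connected finite \'etale Galois cover $\widetilde V\to V'$, with group $G$, such that:
\begin{itemize}
\item the function field of $\widetilde V$ contains $H_0$;
\item over $\widetilde V$, every point $P$ above $\tau=1$ on a component $\Gamma$ is a section, and $P-P_0$ is divisible by $m$ in $J(\widetilde V)$.
\end{itemize}
By Chebotarev's theorem for schemes \cite[Ch.~9]{Se2}, every conjugacy class of $G$ is the Frobenius class of a point of $V'(\F_\lambda)$ for infinitely many primes $\lambda$. Choose such a point for every conjugacy class and every index $j\leqslant\deg_XF$. Take all the primes $\lambda$ distinct and prime to $c\ell_1\ell_2$. Put $M=c\ell_1\ell_2\prod\lambda$.

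\textbf{Step II: Making the class divisible by $m$.}
Let $(g,y)$ be a residual point with $g$ prime to $M$. Choose $w\in\Z^d$ which reduces to the $w$-coordinate of $y$ modulo $g$, to $w_1$ and $w_2$, and to all the points of Step I. The algebra
\[
L=\Q[X]/(F(w,X))=\prod_jL_j
\]
is a curve with denominator $|\delta(w)|$. Since $\delta(w)$ is prime to $g$, we have $(g,y)=[\fa]$ for a cyclic ideal $\fa=\prod_j\fa_j$ of this curve.

The Galois group of the fibre of $\widetilde V$ over $w$ meets every conjugacy class of $G$, so it equals $G$. Thus the fibre is a Galois number field $\widetilde L$, into which every $L_j$ embeds. Every element of $G$ is a Frobenius above one of the primes $\lambda$ of index $j$.

Let $H_j$ be the ray class field of $L_j$ modulo $(c\delta(w))^k$. By the previous paragraph, $L_j$ has a prime $\fl_j$ of degree one, above a prime $\lambda$ of index $j$, with the same Artin symbol as $\fa_j$ on $H_j\cap\widetilde L$. So the ray class of $\fa_j\fl_j^{-1}$ contains a prime $\fp_j$ whose norm is a large prime $p_j$ splitting completely in $\widetilde L$. Take the $p_j$ distinct. Then $(g,y)$ is $D$-linked to $[\prod_j\fp_j\fl_j]$. We remove the bounded factor $\prod_j\Nm\fl_j$.

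\textbf{Step III: Comparison with the base point.}
Let $y_j\in\CY(\F_{p_j})$ be the image of $\fp_j$. Choose a prime of $\widetilde L$ above $\fp_j$, and let $\fp'_j$ be its restriction to $K$. Then $y_j$ is the image of a point $P\in\Gamma(\F_{\fp'_j})$ above $\tau=1$, on some component $\Gamma$, and $P-P_0=m\zeta$ with $\zeta\in J(\F_{\fp_j'})$. Let $y'_j\in\CY(\F_{p_j})$ be the image of $P_0$.

Write $\zeta=\zeta_1+\zeta_2$, with the order of $\zeta_i$ prime to $\ell_i$. Let $\Delta_0$ be a sum of $e$ distinct rational points containing $P_0$ but not $P$, and put $\Delta_2=\Delta_0-P_0+P$. By (J2), some sum $\Delta_1$ of $e$ distinct rational points has class $\Delta_0+m\zeta_1$. Apply Lemma \ref{le:relation} to $(\Delta_1,\Delta_0)$ and to $(\Delta_2,\Delta_1)$. It shows that $y_j-y_j'$ is a sum of four relations. By its proof, one of the four curves has a prime above $y_j$ with residue field $\F_{p_j}$.

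\textbf{Step IV: From relations to links.}
Let $C$ be the product, over all $j$, of these four curves and of the curve $(K,P_0)$. It has degree $\leqslant D$ and denominator $q_0$. On $C$, let $\fa'$ be the product of the primes above the $y_j$ just found, and let $\fb=\prod_j\fp_j'$. Both ideals are cyclic, and $[\fa']=[\prod_j\fp_j]$.

By Step III there is $a\equiv1\pmod\fm$ on $C$ such that the divisor $\fa'-\fb-\dv(a)$ has boundedly many terms and has image $0$ in $\CY$. All its primes have prime residue fields. So it is a sum of boundedly many differences $\fq-\fq'$, where $\fq$ and $\fq'$ have the same image in $\CY$.

Each difference costs one link. Indeed, any ray class modulo $\fm$ on $C$ contains a cyclic ideal $\fq\fc$ with $\Nm\fc$ prime to $\Nm\fq$, and $[\fq\fc]=[\fq'\fc]$. Therefore boundedly many links lead from $[\fa']$ to $[\fb]$.

Finally, $\fb$ lives on a product of copies of the curves $(K,P_0)$. There are finitely many such products, and each has finitely many ray classes modulo $\fm$. So one more link brings $[\fb]$ into a fixed finite set. The last assertion of the theorem follows from Proposition \ref{prop:link}.\qed

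\section{The hypersurfaces $gv=F(z)$}\label{se:uv}

Let $F\in\Q[z]$ be any non-constant squarefree polynomial. Let $H$ be the hypersurface $F=0$, and let $Z\subset H$ be closed and nowhere dense. Put
\[
S=\{gv=F(z)\},\qquad S^\circ=\{(g,v,z)\in S:\ g\neq0,\ \text{ or }\ v\neq0\text{ and }z\notin Z\}.
\]

\begin{thm}\label{thm:S}
The variety $S^\circ$ satisfies \PP. If $H$ is smooth, then so does $S$.
\end{thm}

\begin{proof}
We may add a dummy variable and make linear changes of coordinates. So we may assume that $F$ is as in \S\ref{se:setting}. We choose $\delta$ to vanish on $Z$.

\textbf{Step I: Mobility.}
For a general vector $e$, the polynomial $F$ is non-constant on every line of direction $e$. Choose finitely many such vectors spanning the $z$-space, and non-zero polynomials $\rho_e$, invariant along $e$, whose common zero set is $Z$. Define $\Ga$-actions on $S$ by
\[
\alpha_e(s):\ z\mapsto z+sv^2\rho_e(z)e,\ \ v\text{ fixed};\qquad\quad\beta_e(s):\ z\mapsto z+sg^2e,\ \ g\text{ fixed}.
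\]
The remaining coordinate is adjusted as in \eqref{eq:aut}. These actions preserve the smooth variety $S^\circ$.

Start from any point of $S^\circ$. The $\alpha_e$ make $g$ non-zero, and the $\beta_e$ then make $z$ generic. One more $\alpha_e$ makes $g$ generic, and the $\beta_e$ then make $(g,z)$ generic. So $S^\circ$ is mobile.

If $H$ is smooth, replace $v^2\rho_e$ by $v$ and $g^2$ by $g$. The same argument shows that $S$ is mobile. At a point with $g=v=0$ one uses that $\alpha_e(s)$ adds $s\,\partial_eF(z)$ to $g$.

\textbf{Step II: Covering in $S$.}
The open subset $S'=\{(g,v\delta)\neq(0,0)\}$ is big in $S$ and is contained in $S^\circ$. Apply Proposition \ref{prop:moving} to $S'$ and the function $g$, with $T$ containing the prime factors of the integer $M$ of Theorem \ref{thm:residual}. It is enough to cover the resulting set $\Sigma_1$ in $S'$.

For a point of $\Sigma_1$, the part of $g$ supported on $T$ is bounded. Modulo the other part, $z$ defines a residual point. So $\Sigma_1$ is covered in $S$, by Theorem \ref{thm:residual} and \eqref{eq:aut}.

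\textbf{Step III: Covering in $S'$.}
Let $(g,v,z)\in S(\Q[t])$ be one of the families, with $g\neq0$. Write $g=g_1g_2$ in $\Q[t]$, where $g_1$ has no common factor with $\delta(z)$ and $g_2$ divides a power $\delta(z)^j$. On $\Sigma_1$ the fractional ideal $(g,\delta^j)$ takes finitely many values. So $g_2(t)$ takes finitely many values $c$, all non-zero, at the integer points $t$ which map to $\Sigma_1$. For each $c$ consider the family
\[
(t,\kappa)\mapsto\Bigl(cg_1,\ \frac{F(z+g_1\kappa)}{cg_1},\ z+g_1\kappa\Bigr).
\]
The preimage of $S'$ is big. Indeed, the locus $g_1=\delta(z)=0$ has codimension $\geqslant2$. Where $g_1=0$ and $\delta(z)\neq0$, the second coordinate is a non-constant affine function of $\kappa$.

The points $(t,0)$ with $g_2(t)=c$ which map to $\Sigma_1$ form an integral subset of this preimage. We conclude by Theorem \ref{thm:big}.
\end{proof}

\section{Arbitrary varieties}\label{se:general}

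We now prove the results of the introduction. We use Jouanolou's theorem \cite{Jo}: every quasi-projective variety has a torsor under a vector bundle whose total space is affine.

\subsection{Proof of Theorem \ref{thm:core}}
By Weil restriction we may assume that $k=\Q$. Take a Jouanolou torsor over $X$. Integral sets lift to it, by Lemma \ref{le:lift}. Its pullback to $\A^n$ is an affine space, by the Quillen--Suslin theorem. So we may assume that $X$ is closed in $\A^m$. Let $\Sigma\subset\Phi(\Q^n)$ be integral.

\textbf{Step I: The boundary.}
By Hironaka's theorem, $\Phi$ extends to a proper morphism $X'\to X$, where $X'\supset\A^n$ is smooth, irreducible and quasi-projective, and $X'\setminus\A^n$ is a divisor. The set of $a\in\Q^n$ with $\Phi(a)\in\Sigma$ is integral in $X'$. If the divisor is empty we are done, so assume that it is not.

Let $\CT$ be a Jouanolou torsor over the $\Gm$-torsor of this reduced divisor. Then $\CT$ is smooth and affine, and the preimage of the boundary is a reduced principal divisor $\CE=\{\gamma=0\}$. The map $\CT\setminus\CE\to\A^n$ can be written $A/\gamma^b$, where $b\geqslant1$ and $A$ is a vector of regular functions. By construction,
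\begin{equation}\label{eq:regular}
\Phi(A/\gamma^b)\ \text{ is regular on }\CT.
\end{equation}
The set $\Sigma$ is the image of an integral subset of $\CT(\Q)$ on which $\gamma\neq0$.

\textbf{Step II: Projection to a hypersurface.}
Embed $\CT$ in $\A^r$, and let $\nu=\dim\CT$. Let $\Lambda$ be the space of linear maps $\A^r\to\A^\nu$, and define
\[
\pi:\CT\times\Lambda\to\A^\nu\times\Lambda,\qquad(\xi,\lambda)\mapsto(\lambda\xi,\lambda).
\]
Its restriction to $\CE\times\Lambda$ is finite over a dense open subset of $\Lambda$. So the closure of $\pi(\CE\times\Lambda)$ is a hypersurface $H$. Let $F$ be its reduced equation, and write $F\circ\pi=\gamma\omega$. Let $H^\circ\subset H$ be the largest open subset over which $\CE\times\Lambda\to H$ is an isomorphism and $\pi$ is \'etale along $\CE\times\Lambda$.

Fix a geometric point $\xi$ of $\CE$. As $\dim\CE=\nu-1$, a general $\lambda$ is \'etale on $\CT$ at $\xi$ and sends no other point of $\CE$ to $\lambda\xi$. For such $\lambda$, Nakayama's lemma gives $\pi(\xi,\lambda)\in H^\circ$. So $H^\circ$ is dense in $H$, and its preimage in $\CE\times\Lambda$ maps onto $\CE$. A section of an \'etale morphism is an open immersion. Hence $\pi^{-1}(H)$ coincides with $\CE\times\Lambda$ near this preimage, and $\omega$ is invertible there.

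Let $\CU$ be obtained from $\CT\times\Lambda$ by deleting the points of $\CE\times\Lambda$ which do not lie over $H^\circ$. With $Z=H\setminus H^\circ$ and the notation of Section \ref{se:uv}, we get a morphism
\[
(\gamma,\omega,\pi):\CU\to S^\circ.
\]
The map $\CU\to\CT$ is surjective, so it has constant sections locally. Its fibres outside $\CE$ equal $\Lambda$. By Lemma \ref{le:lift}, $\Sigma$ is the image of an integral set $\Sigma'\subset\CU(\Q)$ on which $\gamma\neq0$. By Theorem \ref{thm:S}, the image of $\Sigma'$ in $S^\circ$ is covered.

\textbf{Step III: Constructing families in $X$.}
Let $(g,v,z)\in S^\circ(R)$ be one of the families, with $R=\Q[t]$ and $g\neq0$. Let $\rho\geqslant1$ bound the degree of $\Phi$, and put $l=b\rho$.

Modulo $g$, the point $z$ lies in $H^\circ$, so it comes from a unique point of $\CE\times\Lambda$. Since $\pi$ is \'etale there, that point lifts uniquely to $\xi\in\CU(R/g^l)$ with $\pi(\xi)=z$. Both $v$ and $\omega(\xi)$ are units of $R/g^l$. So $\gamma(\xi)=\varepsilon g$, where $\varepsilon=v/\omega(\xi)$ is a unit. Choose $\widetilde A\in R^n$ lifting $\varepsilon^{-b}A(\xi)$.

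Let $\Phi^h$ be the homogenization of $\Phi$ in degree $\rho$. By \eqref{eq:regular}, $\gamma^l$ divides $\Phi^h(A,\gamma^b)$. Evaluating at $\xi$, we find that $g^l$ divides $\Phi^h(\widetilde A,g^b)$. Hence
\[
\Psi(t,\kappa)=\Phi\Bigl(\frac{\widetilde A+g^l\kappa}{g^b}\Bigr),\qquad\kappa\in\A^n,
\]
is a polynomial map. It takes its values in $X$, because $X$ is closed.

\textbf{Step IV: The families cover $\Sigma$.}
On $Y=\CU\times_{S^\circ}\Spec R$ we have $(\gamma,\omega,\pi)=(g,v,z)$. The first projection and $\xi$ give two maps from the subscheme $g^l=0$ of $Y$ to $\CU$. They agree modulo $g$, and they have the same composite with $\pi$. So they are equal. Thus $\varepsilon=1$ on this subscheme, and the entries of $A-\widetilde A$ lie in the ideal sheaf $g^l\CO_Y$.

The points $(P,t)$ of $Y$ with $P\in\Sigma'$ and $t$ integral form an integral set, on which $g\neq0$. On each member of a finite open cover of $Y$, the quotient
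\[
\kappa=\bigl(A(P)-\widetilde A(t)\bigr)/g(t)^l
\]
is given by regular functions. So it has bounded denominator. For this $\kappa$, the value $\Psi(t,\kappa)$ is the image of $P$ in $X$. Therefore $\Sigma$ is covered.\qed

\subsection{Proof of Theorems \ref{thm:criterion} and \ref{thm:uv}}
Let $\Psi:\A^r\to X\subset\A^m$ be a family, and let $c\geqslant1$ be a common denominator of its coefficients. The set of $t\in\CO_k^r$ with $\Psi(t)\in\CO_k^m$ is a union of classes $t_0+c\CO_k^r$. For each such class, $\Psi(t_0+ct)$ has coefficients in $\CO_k$. So if $X(k)\cap\CO_k^m$ is covered, it is a finite union of polynomial families.

Thus (ii)$\Rightarrow$(i) in Theorem \ref{thm:criterion} follows from Theorem \ref{thm:core}, and Theorem \ref{thm:uv} follows from Theorem \ref{thm:S}. The implication (i)$\Rightarrow$(ii) holds because $\CO_k^r$ is Zariski dense in $\A^r$.\qed

\subsection{Proof of Corollary \ref{cor:examples}}
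(i) The equation $x^3+yz+1=0$ is a case of Theorem \ref{thm:uv}. Now let $xyz+t^2+1=0$. No rational prime divides $t+i$ in $\Z[i]$. So $t+i=\alpha\beta\gamma$, where $\alpha,\beta,\gamma$ are Gaussian integers of norms $|x|,|y|,|z|$. It therefore suffices to cover the integer points of the variety $\operatorname{Im}(\alpha\beta\gamma)=1$ in $\A^6$.

The pairs $(\alpha,\beta)$ which occur form an integral subset of the big open set of $\A^4$ where $(\operatorname{Re}\alpha\beta,\operatorname{Im}\alpha\beta)\neq(0,0)$. They are covered, by Theorem \ref{thm:big}. On each family, the linear equation in $\gamma$ has a polynomial solution $\gamma_0$. Every integer solution is then $\gamma_0+s\,\overline{\alpha\beta}$, with $s$ of bounded denominator.

(ii) Let $X(d_1,\dots,d_r)$ be the variety of polynomial matrices of determinant $1$ whose $j$-th column has degree $\leqslant d_j$. We show by induction on $\sum d_j$ that its rational points are the values of finitely many morphisms from affine spaces at rational points. For $\sum d_j=0$ this is Gaussian elimination.

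Otherwise take a rational point, and let $v_j$ be the coefficient of $\tau^{d_j}$ in its $j$-th column. The $v_j$ are linearly dependent. Among the indices occurring in a relation, choose $j$ with $d_j$ maximal. Then $d_j>0$, because the determinant is non-zero. Subtract from column $j$ suitable constant multiples of $\tau^{d_j-d_i}$ times column $i$, for the $i\neq j$ with $d_i\leqslant d_j$. This lowers $d_j$ by one. The inverse operation is a morphism
\[
X(d_1,\dots,d_j-1,\dots,d_r)\times\A^{r'}\to X(d_1,\dots,d_r),
\]
which completes the induction. We conclude by Theorem \ref{thm:criterion}.\qed

\end{document}
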